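# Second-Order Capacity of Linear-Gaussian Multiuser Channels and the Optimality of Random Precoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal second-order coding rates of the multiaccess channel $y=\sum_u H_ux_u+z$ for any fixed number of users, arbitrary channel matrices of bounded norm, and every average error probability. Up to $o(\sqrt n)$ nats, the best code of length $n$ performs as an explicit normal approximation optimized over the transmit covariances, and linearly precoded random codes attain this limit. For the classical two-user Gaussian multiaccess channel we evaluate the result at every boundary point of the capacity region. The known spherical-code bound is optimal at the corner points, and strictly suboptimal between them for error probabilities below $1/2$. In that range, any number of users can attain the sum rate of a single transmitter holding their total power, including its $\sqrt n$ term. The main technical contribution is a central limit theorem for the cross-correlations between the codewords of an arbitrary good code.

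## I. Introduction

Let $U$ users share a channel with output
$$
y=\sum_{u=1}^U H_ux_u+z,\qquad z\sim\mathcal N(0,I_n). \tag{1}
$$
The matrices $H_u\in\mathbb R^{n\times n}$ are fixed and known, and may describe multi-antenna, dispersive or time-varying channels. A complex channel of dimension $L$ is the case $n=2L$. User $u$ sends one of $M_u$ equiprobable messages, independently of the others, and each of its codewords satisfies $\|x_u\|^2\le nP_u$. We write $\varepsilon_n^*(M)$ for the infimum, over all codes, of the average probability that some message is decoded incorrectly.

Çakmak, Yan, Fengler, Caire and Liu [1] study (1) with random precoding, $x_u=\Xi_us_u$. They give a message passing receiver with a finite-sample analysis, and find numerically that random precoding can outperform orthogonal frequency-division multiple access (OFDMA). Their analysis takes the transmission scheme as given. This raises a more basic question: at finite block length, how does random precoding compare with the best possible code?

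To first order in $n$, linearly precoded Gaussian codebooks are optimal [2], [3]. The next term, of order $\sqrt n$, sets the block length needed to approach capacity. It is known for one user [4], [5]. For several users it has, to our knowledge, remained open even when $U=2$ and $H_1=H_2=I$; see [6], [7].

### A. Overview of Contributions

Theorem 1 gives matching upper and lower bounds on $\varepsilon_n^*$ at the $\sqrt n$ scale for the general model (1). It needs no stationarity of the channel, no uniqueness of the optimal input, and no restriction on the rate point. It shows that random precoding, with suitable singular values and a constraint on finitely many quadratic forms of the codewords, is second-order optimal among all codes.

For $H_u=I$, Theorem 2 gives the complete two-user second-order region in closed form, and Theorem 3 gives the optimal sum rate for any number of users. Both improve on the known achievability bounds, and both have matching converses.

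The converse must control the inner products between different users' codewords, although the message tuples that are decoded correctly need not form a product set. We extract a subcode on which correct decoding is almost independent of every product event. Its output is then shown to be nearly Gaussian, and Cramér's decomposition theorem transfers this property to each user.

### B. Related Works

MolavianJazi and Laneman [8] and Scarlett, Martinez and Guillén i Fàbregas [9] obtained the spherical-code achievability bound for two users. Yavas, Kostina and Effros [10] refined it and treated $U$ users. Coded time sharing, which underlies our optimal power profiles, appears in the second-order bounds of [9], [11]. With degraded message sets, where one encoder knows both messages, the exact region was found by Scarlett and Tan [12].

For independent messages, strong converses rest on the wringing method of Dueck and Ahlswede [13]. Fong and Tan [14] obtained a remainder $O(\sqrt{n\log n})$ for the Gaussian channel. Kosut [7] reduced it to $O(\sqrt n)$ for two users, with a constant that does not match achievability. That is the strongest converse we know of. First-order achievability with message passing receivers is studied in [15].

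Several of our tools are borrowed:

- Lemma 1 is a density-increment argument of the kind used for regular pairs in graph theory [16].
- Weighting by the probability of correct decoding follows the change-of-measure method [17].
- Lemma 2 adapts the Poincaré argument of Polyanskiy and Verdú [18].
- Talagrand's inequality was applied to multiuser converses by Polyanskiy and Wu [19].
- The threshold decoder and the bound (11) are standard [20].

### C. Organization

Section II explains the form of the result, and Section III states it. Section IV treats the classical Gaussian multiaccess channel. Section V proves Theorem 1, and Section VI concludes. The appendices contain the probabilistic tools and the remaining proofs.

### D. Notations

Logarithms are natural. The letters $S,T$ denote nonempty subsets of $[U]$, and $a_S=\sum_{u\in S}a_u$ for quantities $a_u$ indexed by users. The norms $\|\cdot\|_2$, $\|\cdot\|_F$ and $\|\cdot\|_1$ are the spectral, Frobenius and trace norms. We write $\varphi$ for the density of $\mathcal N(0,I_n)$, $\Phi$ for the standard normal distribution function, and $x_\pm=\max(\pm x,0)$. The symbol $c$ denotes constants independent of $n$, which may change between occurrences.

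## II. Basic Aspects of the Information Density

Let $\mathcal K_n$ be the set of tuples $K=(K_1,\dots,K_U)$ with $K_u\succeq0$ and $\operatorname{tr}K_u\le nP_u$. For $K\in\mathcal K_n$ put
$$
\Lambda_u=H_uK_uH_u^\top,\qquad \Sigma_S=I+\Lambda_S,\qquad J_S=\tfrac12\log\det\Sigma_S .
$$
Let $Q_S=\mathcal N(0,\Sigma_S)$, with density $q_S$. For any received codewords $X_u=H_ux_u$, expanding the square gives
$$
i_S:=\log\frac{\varphi(z)}{q_S(X_S+z)}=J_S+\xi_S+N_S, \tag{2}
$$
where
$$
\xi_S=\frac12\sum_{u\in S}\Big(X_u^\top\Sigma_S^{-1}X_u-\operatorname{tr}(\Lambda_u\Sigma_S^{-1})\Big),
$$
$$
N_S=\sum_{\substack{u<v\\u,v\in S}}X_u^\top\Sigma_S^{-1}X_v+X_S^\top\Sigma_S^{-1}z-\frac12\Big(z^\top(I-\Sigma_S^{-1})z-\operatorname{tr}(I-\Sigma_S^{-1})\Big).
$$

Decoding succeeds essentially when $i_S$ exceeds $\sum_{u\in S}\log M_u$ for every $S$. Each user can suppress its own contribution to $\xi_S$ by selecting its codewords. The first sum in $N_S$ involves pairs of users, who cannot coordinate.

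If the $X_u\sim\mathcal N(0,\Lambda_u)$ are independent, then $(N_S)_S$ is centered with covariance
$$
\begin{aligned}
V_{S,T}(K)={}&\sum_{\substack{u<v\\u,v\in S\cap T}}\operatorname{tr}(\Lambda_u\Sigma_S^{-1}\Lambda_v\Sigma_T^{-1})+\sum_{u\in S\cap T}\operatorname{tr}(\Lambda_u\Sigma_S^{-1}\Sigma_T^{-1})\\
&+\tfrac12\operatorname{tr}\big((I-\Sigma_S^{-1})(I-\Sigma_T^{-1})\big).
\end{aligned}\tag{3}
$$
Since $\Lambda_u\preceq\Sigma_S$ for $u\in S$, we have $V_{S,S}\le cn$ uniformly in $K$. We will show that no code gains from a non-Gaussian law of $(N_S)_S$.

## III. The Second-Order Framework

**Assumption 1 (Model Assumptions).** The number of users $U$ and the powers $P_u>0$ are fixed, and $\|H_u\|_2\le h_0$ for a constant $h_0$.

**Definition 1 (Normal Approximation).** For $b\in\mathbb R^U$ let
$$
\Psi_n(b)=\sup_{K\in\mathcal K_n}\mathbb P\big(J_S(K)+G_S\ge b_S\ \text{ for all }S\big), \tag{4}
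$$
where $(G_S)_S$ is a centered Gaussian vector with covariance $V(K)$.

**Theorem 1 (Main Result).** *Let Assumption 1 hold, fix $\delta>0$, and put $b_u=\log M_u$. Then*
$$
\Psi_n(b+\delta\sqrt n\,\mathbf 1)-o(1)\ \le\ 1-\varepsilon_n^*(M)\ \le\ \Psi_n(b-\delta\sqrt n\,\mathbf 1)+o(1), \tag{5}
$$
*where $o(1)$ is uniform in $M$ and in the channel matrices.*

The proof is given in Section V.

**Remark 1 (Random Precoding).** The lower bound is attained by codewords $K_u^{1/2}g$, where $g$ is a standard Gaussian vector conditioned on the event (12) below. Equivalently, user $u$ applies the precoder $\Xi_u=K_u^{1/2}O_u$, with $O_u$ Haar orthogonal, to Gaussian signals $s_u$, and discards those for which $O_us_u$ violates (12).

**Remark 2 (Strong Converse).** If the error probability stays below a constant less than one, (5) gives $K\in\mathcal K_n$ with $b_S\le J_S(K)+O(\sqrt n)$ for all $S$. This extends the order of the remainder in [7] to all channels of the form (1).

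## IV. The Classical Gaussian Multiaccess Channel

In this section $H_u=I$ and $P=\sum_uP_u$. Define
$$
\mathsf C(x)=\tfrac12\log(1+x),\qquad \mathsf V(x)=\tfrac12\big(1-(1+x)^{-2}\big),\qquad V^+=\mathsf V(P)+\frac{\sum_{u<v}P_uP_v}{(1+P)^2}.
$$
Here $V^+$ is the sum-rate dispersion achieved by spherical codes [8]–[10].

### A. The Two-User Region

The capacity region is given by $R_u\le\mathsf C(P_u)$ and $R_1+R_2\le\mathsf C(P)$. Fix a boundary point with $R_1,R_2>0$, and label the users so that $R_1/P_1\ge R_2/P_2$. Then $R_2/P_2\le \mathsf C(P)/P$, so $R_2<\mathsf C(P_2)$.

The function
$$
h(p)=\frac{\mathsf C(P)-\mathsf C(p)}{P-p}=\int_0^1\mathsf C'\big(p+s(P-p)\big)\,ds
$$
is convex and strictly decreasing on $[0,P]$. When $R_1+R_2=\mathsf C(P)$ we have $h(P_1)\le R_2/P_2\le h(0)$. We may therefore define $p_0\in[0,P_1]$ and $V^-$ by
$$
h(p_0)=\frac{R_2}{P_2},\qquad V^-=\mathsf V(P)+\frac{p_0P_2}{(1+P)^2}. \tag{6}
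$$

**Theorem 2 (Two Users).** *Let $\log M_u=nR_u+\sqrt nL_u+o(\sqrt n)$ and $L=L_1+L_2$. Then $\varepsilon^*=\lim_n\varepsilon_n^*(M)$ exists and is as follows.*

*(a) If $R_1=\mathsf C(P_1)$ and $R_1+R_2<\mathsf C(P)$, then $\varepsilon^*=\Phi\big(L_1/\sqrt{\mathsf V(P_1)}\big)$.*

*(b) If $R_1=\mathsf C(P_1)$ and $R_1+R_2=\mathsf C(P)$, then $\varepsilon^*=1-\mathbb P(G\ge L_1,\ G'\ge L)$. Here $(G,G')$ is centered Gaussian with variances $\mathsf V(P_1)$ and $V^+$, and covariance*
$$
\frac{P_1(2+P)}{2(1+P_1)(1+P)}. \tag{7}
$$

*(c) If $R_1<\mathsf C(P_1)$ and $R_1+R_2=\mathsf C(P)$, then*
$$
\varepsilon^*=\begin{cases}\Phi\big(L/\sqrt{V^-}\big),&L\le0,\\[2pt] \Phi\big(L/\sqrt{V^+}\big),&L\ge0.\end{cases}
$$

Part (a) follows from known results and is included for completeness. Part (b) shows that the bound of [8], [9] is exact at the corners.

In part (c) we have $V^-<V^+$, so that bound is not tight for error probabilities below $1/2$. The optimum is approached when user 2 occupies a fraction $P_2/(P-p_0)$ of the dimensions and user 1 fills the total power up to a flat level.

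### B. The Sum Rate for Any Number of Users

**Theorem 3 (Sum Rate).** *For $\varepsilon\in(0,1)$, the largest value of $\sum_u\log M_u$ among codes with error probability at most $\varepsilon$ is*
$$
n\mathsf C(P)+\sqrt{nV_\varepsilon}\,\Phi^{-1}(\varepsilon)+o(\sqrt n),\qquad V_\varepsilon=\begin{cases}\mathsf V(P),&\varepsilon\le1/2,\\ V^+,&\varepsilon\ge1/2.\end{cases}
$$
*It is attained with rates proportional to the powers.*

Theorems 2 and 3 are proved in Appendix C.

### C. Random Precoding versus OFDMA

Take $P_1=P_2=10$, equal rates and $\varepsilon=10^{-3}$. Writing the sum rate as $n\mathsf C(P)-\beta\sqrt n+o(\sqrt n)$, we obtain:

| Scheme | $\beta$ |
|---|---|
| OFDMA with two equal bands, evaluated by [5] | 3.29 |
| Spherical codes [8], [9] | 2.63 |
| Optimum (Theorem 3) | 2.18 |

The optimal users are almost orthogonal, which removes the cross term in (3). They share a narrow band, which lets the receiver pool their noise fluctuations.

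## V. Proof of Theorem 1

It suffices to prove (5) along arbitrary sequences of channels and message sizes, and we pass to subsequences freely. The tools (F1)–(F6) are listed in Appendix A. The lemmas are proved in Appendix B.

### A. Extraction of a Subcode

Consider a sequence of codes whose average success probabilities satisfy $\rho_n\ge\rho_0>0$. Constants may depend on $\rho_0$. For a message tuple $m$, let $\mathcal D_m$ be its decoding region and let $p(m)=\mathbb P(y\in\mathcal D_m\mid m)$.

A *box* is a product $\mathcal A=\mathcal A_1\times\dots\times\mathcal A_U$ of nonempty message sets. Let $\rho(\mathcal A)$ be the mean of $p$ on $\mathcal A$. When $\rho(\mathcal A)>0$, we use three laws on $\mathcal A$:
$$
\nu=\text{uniform},\qquad \mu(m)=\frac{p(m)\nu(m)}{\rho(\mathcal A)},\qquad \pi=\mu_1\otimes\dots\otimes\mu_U,
$$
where the $\mu_u$ are the marginals of $\mu$. Under each of them, $z$ is an independent standard Gaussian vector.

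Put $\eta=n^{-1/4}$. Call $\mathcal A$ *balanced* if $\mu(\mathcal B)\le\nu(\mathcal B)^{1-\eta}$ for every box $\mathcal B\subseteq\mathcal A$.

**Lemma 1.** *Every box $\mathcal B$ with $\rho(\mathcal B)>0$ contains a balanced box $\mathcal A$ with*
$$
\rho(\mathcal A)\ge\rho(\mathcal B),\qquad \log|\mathcal A|\ge\log|\mathcal B|-\eta^{-1}\log(1/\rho(\mathcal B)).
$$
*For $n\ge16$, every balanced box has the following properties.*

*(i) The total variation distance between $\pi$ and $\nu$ is at most $U\eta$, and $\mu\le2^U\pi/\rho(\mathcal A)$.*

*(ii) For every partition into $k$ boxes, $\sum_{\mathcal B}|\mu(\mathcal B)-\nu(\mathcal B)|\le2(k^\eta-1)$.*

*(iii) For complex functions with $|f_u|\le1$, we have $\big|\mathbb E_\mu\prod_uf_u(m_u)-\mathbb E_\pi\prod_uf_u(m_u)\big|\le c\eta$.*

Call a balanced box *admissible* if $\rho(\mathcal A)\ge\rho_0/2$ and $\log|\mathcal A|\ge b_{[U]}-\sqrt n$. To such a box we attach the second-moment matrices
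$$
K_u=\mathbb E_{\mu_u}[x_ux_u^\top],
$$
which form a tuple in $\mathcal K_n$, and all the quantities of Section II. In particular $\mathbb E_\mu\xi_S=0$. Let $\widehat Q_S$ be the law of $X_S+z$ under $\mu$.

**Lemma 2.** *There is a constant $c_0$ such that, for every admissible box and every $S$, the number $\Delta_S=J_S-b_S+c_0\sqrt n$ satisfies*
$$
\sqrt n\le\Delta_S\le cn,\qquad D(\widehat Q_S\|Q_S)\le\Delta_S,\qquad \mathbb E_\mu\big[(\xi_S)_-^2\big]\le c\Delta_S^2. \tag{8}
$$

The next lemma removes the terms $\xi_S$. The difficulty is that they are defined through the second moments of the subcode itself, which change whenever the subcode is restricted.

**Lemma 3.** *There are admissible boxes with $\rho(\mathcal A)\ge\rho_n-o(1)$ and $\log|\mathcal A|\ge b_{[U]}-o(\sqrt n)$ for which $\xi_S/\Delta_S\to0$ in $\nu$-probability for every $S$.*

### B. The High-Dimensional Equivalent

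Fix the boxes of Lemma 3. Along a subsequence, $V(K)/n$ converges to a matrix $V^\infty$, and
$$
\sigma_S=\lim_n\frac{J_S-b_S}{\sqrt n}\in(-\infty,\infty]
$$
exists for each $S$. Call $S$ *tight* if $\sigma_S<\infty$.

By submodularity (F5) and the lower bound in (8), a nonempty intersection of tight sets is tight. So every user $u$ that belongs to a tight set belongs to a smallest one, denoted by $S(u)$.

**Lemma 4.** *Let $S$ be tight and $u\in S$. Put $W=\Sigma_S^{-1/2}X_u$ and $\Gamma=\mathbb E_\pi WW^\top\preceq I$. The following hold under $\pi$.*

*(a) For deterministic symmetric matrices $A$ of bounded spectral norm, $W^\top AW=\operatorname{tr}(A\Gamma)+o_P(n)$.*

*(b) If $\theta$ is independent of $W$ and $\|\mathbb E\theta\theta^\top\|_2\le c$, then*
$$
\mathbb E\big[e^{\mathrm i\theta^\top W/\sqrt n}\,\big|\,\theta\big]-e^{-\theta^\top\Gamma\theta/(2n)}\to0\quad\text{in probability}.
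$$

We now deduce that, under $\pi$,
$$
(N_S/\sqrt n)_{S\text{ tight}}\ \Longrightarrow\ (G_S^\infty)_{S\text{ tight}},\qquad G^\infty\sim\mathcal N(0,V^\infty). \tag{9}
$$

Only users belonging to tight sets appear in (9). For these put $W_u=\Sigma_{S(u)}^{-1/2}X_u$ and $\Gamma_u=\mathbb E_\pi W_uW_u^\top$. Put also $W_0=z$ and $\Gamma_0=I$.

If $S$ is tight and contains $u$, then $\Sigma_{S(u)}\preceq\Sigma_S$, so $\|\Sigma_S^{-1/2}\Sigma_{S(u)}^{1/2}\|_2\le1$. Any fixed linear combination over tight sets can therefore be written as
$$
\sum_St_SN_S=\sum_{u\ge1}\theta_u^\top W_u+\big(z^\top A_0z-\operatorname{tr}A_0\big),\qquad \theta_u=\sum_{0\le v<u}A_{uv}W_v, \tag{10}
$$
with deterministic matrices $A_{uv}$ and $A_0=A_0^\top$ of bounded norm.

The vector $\theta_u$ is independent of $W_u$, and $\|\mathbb E\theta_u\theta_u^\top\|_2\le c$. Expand $\theta_u^\top\Gamma_u\theta_u$. The terms involving two different vectors $W_v$ are $O_P(\sqrt n)$ by (F6). Lemma 4(a), and (F4) for $v=0$, handle the remaining terms. Hence
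$$
\theta_u^\top\Gamma_u\theta_u=\sum_{0\le v<u}\operatorname{tr}(\Gamma_uA_{uv}\Gamma_vA_{uv}^\top)+o_P(n).
$$

Integrate out the $W_u$ in decreasing order of $u$ using Lemma 4(b), and then integrate out $z$ using (F4). This gives
$$
\mathbb E\,e^{\mathrm i\sum_St_SN_S/\sqrt n}=\exp\Big(-\frac1{2n}\Big[\sum_{0\le v<u}\operatorname{tr}(\Gamma_uA_{uv}\Gamma_vA_{uv}^\top)+2\operatorname{tr}A_0^2\Big]\Big)+o(1).
$$
The bracket is the variance of (10) for independent $X_u\sim\mathcal N(0,\Lambda_u)$, so it equals $t^\top V(K)t$. This proves (9).

### C. The Converse

Suppose the upper bound in (5) fails. Then along a subsequence there are codes with $\rho_n\ge\Psi_n(b-\delta\sqrt n\mathbf 1)+\rho_0$ for some $\rho_0>0$, and the preceding construction applies.

Let $|\mathcal A_S|=\prod_{u\in S}|\mathcal A_u|$. For every $\gamma>0$,
$$
\mathbb P_\nu\big(y\in\mathcal D_m,\ i_S\le\log|\mathcal A_S|-\gamma\big)\le e^{-\gamma}. \tag{11}
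$$
To see this, fix the messages outside $S$. On the event in (11) we have $\varphi(z)\le e^{-\gamma}|\mathcal A_S|\,q_S(X_S+z)$. Integrating over the disjoint decoding regions of the $|\mathcal A_S|$ remaining tuples gives the bound.

Take $\gamma=n^{1/4}$. We have $\log|\mathcal A_S|\ge b_S-o(\sqrt n)$. For tight $S$, Lemma 3 gives $\xi_S=o_P(\sqrt n)$ under $\nu$. By (2), (11) and Lemma 1(i),
$$
\rho_n\le\mathbb P_\pi\big(N_S/\sqrt n\ge-\sigma_S-\delta/2\ \text{ for all tight }S\big)+o(1).
$$
Thus (9) yields
$$
\limsup_n\rho_n\le\mathbb P\big(G_S^\infty\ge-\sigma_S-\delta/2\ \text{ for all tight }S\big).
$$

Now use the same tuple $K$ in (4). The constraints for non-tight sets hold with probability tending to one, because $V_{S,S}\le cn$. Therefore
$$
\liminf_n\Psi_n(b-\delta\sqrt n\mathbf 1)\ge\mathbb P\big(G_S^\infty>-\sigma_S-\delta\ \text{ for all tight }S\big).
$$
The last two displays contradict the choice of the codes.

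### D. Achievability

**Lemma 5.** *Fix $k$ and $\delta>0$, and let $r=\lceil n^{1/4}\rceil$ and $g\sim\mathcal N(0,I_n)$. For all sufficiently large $n$, every $K\succeq0$, and all symmetric $B_1,\dots,B_k$ with $\|B_j\|_2\le1$, the event*
$$
g^\top Kg\le\operatorname{tr}K,\qquad |g^\top B_jg-\operatorname{tr}B_j|\le\delta\sqrt n/2\quad(1\le j\le k) \tag{12}
$$
*has probability at least $4^{-r}$.*

Take any sequence of tuples $K\in\mathcal K_n$. For user $u$, apply Lemma 5 to $K_u$ and the matrices $K_u^{1/2}H_u^\top\Sigma_S^{-1}H_uK_u^{1/2}$ with $S\ni u$. Draw its codewords independently as $K_u^{1/2}\tilde g_u$, where $\tilde g_u$ is standard Gaussian conditioned on (12). Every codeword meets the power constraint, and $|\xi_S|\le|S|\delta\sqrt n/4$.

The decoder outputs the unique tuple $m$, if there is one, such that
$$
\log\frac{\varphi(y-X_{[U]}(m))}{q_S(y-X_{S^c}(m))}>b_S+n^{1/3}\quad\text{for all }S. \tag{13}
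$$

Consider a tuple that differs from the transmitted one exactly on $S$. Its codewords in $S$ are independent of $(y,X_{S^c})$, and their law is at most $4^{rU}$ times the unconditioned Gaussian law. The ratio in (13) therefore has conditional mean at most $4^{rU}$. By Markov's inequality and a union bound, some wrong tuple satisfies (13) with probability at most $2^U4^{rU}e^{-n^{1/3}}\to0$.

For the transmitted tuple, the left side of (13) is $i_S$. By (F2) we can write $\tilde g_u=g_u+e_u$, with $g_u$ standard Gaussian and $\mathbb E\|e_u\|^2\le cr$, independently across users and independently of $z$.

Each term of $N_S$ that involves a codeword has the form $\tilde g_u^\top A\tilde g_v$ with $u\ne v$, or $\tilde g_u^\top Az$, where $\|A\|_2\le1$. Replacing $\tilde g$ by $g$ changes it by $O_P(r)$. After this replacement, $N_S$ is a centered quadratic form of bounded norm in standard Gaussian variables.

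By (F4), the vectors $(N_S/\sqrt n)_S$ and $(G_S/\sqrt n)_S$ thus have the same subsequential limits. The bound on $\xi_S$ leaves a margin of at least $3\delta\sqrt n/4$, so the ensemble success probability is at least
$$
\mathbb P\big(J_S+G_S\ge b_S+|S|\delta\sqrt n\ \text{ for all }S\big)-o(1).
$$
Some code in the ensemble does at least as well. Choosing $K$ nearly optimal in (4) completes the proof of Theorem 1. ∎

## VI. Conclusion and Outlook

For every linear-Gaussian multiaccess channel satisfying Assumption 1, the second-order coding problem reduces to an optimization over transmit covariances, and precoded random codes are optimal at that order. For general matrices this optimization has dimension growing with $n$, as the first-order problem does. We solved it explicitly for the classical two-user channel and for the sum rate of $U$ users.

The $o(\sqrt n)$ remainder is not explicit, so the third-order term remains open. The decoder (13) searches over all message tuples, and we do not know whether an efficient receiver such as that of [1] can attain the same $\sqrt n$ term.

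## Appendix A. Preliminaries from High-Dimensional Probability

Below, $g$ is a standard Gaussian vector.

**(F1) Gaussian Poincaré inequality.** For smooth $f$, $\operatorname{Var}f(g)\le\mathbb E\|\nabla f(g)\|^2$.

**(F2) Talagrand's inequality [21].** A random vector $Y$ with law $Q$ can be coupled with $g$ so that $\mathbb E\|Y-g\|^2\le2D(Q\|\mathcal N(0,I))$.

**(F3) Cramér's theorem [22].** If a finite sum of independent real random variables is normal, then each summand is normal. Constants count as normal.

**(F4) Quadratic forms.** For symmetric $A$, the form $g^\top Ag$ has mean $\operatorname{tr}A$ and variance $2\|A\|_F^2$. If $\|A\|_F$ is bounded and $\|A\|_2\to0$, then
$$
\mathbb Ee^{\mathrm i(g^\top Ag-\operatorname{tr}A)}-e^{-\|A\|_F^2}\to0.
$$
This follows by diagonalizing $A$. Applied to linear combinations, it gives joint asymptotic normality.

**(F5) Log-determinants.** On positive semidefinite matrices, $\Lambda\mapsto\log\det(I+\Lambda)$ is concave and 1-Lipschitz in trace norm. Moreover $J_{S\cap T}+J_{S\cup T}\le J_S+J_T$, with $J_\emptyset=0$.

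**(F6) Bilinear forms.** If $W,W'\in\mathbb R^n$ are independent with second-moment matrices $\Gamma,\Gamma'\preceq I$, then
$$
\mathbb E(W^\top AW')^2=\operatorname{tr}(\Gamma A\Gamma'A^\top)\le n\|A\|_2^2.
$$

## Appendix B. Proofs of the Auxiliary Lemmas

### A. Proof of Lemma 1

Choose $\mathcal A$ to maximize $\rho(\mathcal A)|\mathcal A|^\eta$ among the boxes contained in $\mathcal B$. Comparison with $\mathcal B$ gives the two stated bounds, since $|\mathcal A|\le|\mathcal B|$ and $\rho(\mathcal A)\le1$. For a box $\mathcal A'\subseteq\mathcal A$, maximality gives
$$
\mu(\mathcal A')=\frac{\rho(\mathcal A')}{\rho(\mathcal A)}\,\nu(\mathcal A')\le\nu(\mathcal A')^{1-\eta}.
$$
So $\mathcal A$ is balanced.

(i) Remove a single message $m_u$ from $\mathcal A_u$. Balance and Bernoulli's inequality give
$$
1-\mu_u(m_u)\le(1-1/|\mathcal A_u|)^{1-\eta}\le1-(1-\eta)/|\mathcal A_u|.
$$
This also holds when $|\mathcal A_u|=1$. Hence $\pi\ge(1-\eta)^U\nu$. Together with $\mu\le\nu/\rho(\mathcal A)$, this proves (i).

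(ii) By concavity,
$$
\sum_{\mathcal B}(\mu(\mathcal B)-\nu(\mathcal B))_+\le\sum_{\mathcal B}\nu(\mathcal B)^{1-\eta}-1\le k^\eta-1.
$$

(iii) Every box belongs to a partition into at most $U+1$ boxes. So (i) and (ii) prove (iii) for indicator functions. A function with values in $[0,1]$ is an average of indicators, and a complex function with $|f|\le1$ is a combination of four such functions with coefficients $\pm1,\pm\mathrm i$. ∎

### B. Proof of Lemma 2

For $Q\in\{Q_S,\widehat Q_S\}$, put $d_Q(m)=D(\mathcal N(X_S,I)\|Q)$. We first show that
$$
\mathbb E_\mu\big[(b_S-d_Q)_+^2\big]\le cn. \tag{14}
$$

In both cases $Q$ is the law of $W+g$ for some $W$ independent of $g$. Let $q$ be its density. Fix $m$ with $p(m)>0$, and set $f(z)=\log\varphi(z)-\log q(X_S+z)$. Then $\mathbb Ef(z)=d_Q(m)$ and
$$
\nabla f(z)=X_S-\mathbb E[W\mid W+g=X_S+z].
$$
For $Q=\widehat Q_S$, this has norm at most $c\sqrt n$. For $Q=Q_S$, it equals $\Sigma_S^{-1}X_S-(I-\Sigma_S^{-1})z$. In either case (F1) gives $\operatorname{Var}f\le cn$.

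Let $t(m)=Q(\mathcal D_m-X_{S^c})$ and $a=\log(p(m)/(2t(m)))$. By a change of measure,
$$
\mathbb P(y\in\mathcal D_m,\ f\le a\mid m)\le e^at(m)=p(m)/2.
$$
Hence $\mathbb P(f>a)\ge p(m)/2$, and Chebyshev's inequality gives $d_Q(m)\ge a-c\sqrt{n/p(m)}$. Admissibility gives $\log|\mathcal A_S|\ge b_S-\sqrt n$, so
$$
b_S-d_Q(m)\le\sqrt n+\ell(m)+c\sqrt{n/p(m)},\qquad \ell(m)=\log\frac{2|\mathcal A_S|\,t(m)}{p(m)}.
$$

For fixed messages outside $S$, the numbers $t(m)$ sum to at most one. Therefore $\mathbb E_\mu e^{\ell}\le2/\rho(\mathcal A)$, which bounds $\mathbb E_\mu\ell_+^2$. Also $\mathbb E_\mu[1/p]\le1/\rho(\mathcal A)$. This proves (14).

Averaging (2) over $z$ gives
$$
d_{Q_S}=J_S+\xi_S+\chi_S,\qquad \chi_S=\sum_{\substack{u<v\\u,v\in S}}X_u^\top\Sigma_S^{-1}X_v.
$$
Under $\pi$, the vectors $\Sigma_S^{-1/2}X_u$ are independent with second-moment matrices at most $I$. So $\mathbb E_\mu\chi_S^2\le cn$ by (F6) and Lemma 1(i).

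Using $\mathbb E_\mu\xi_S=0$ and (14) for $\widehat Q_S$, we get
$$
0\le D(\widehat Q_S\|Q_S)=\mathbb E_\mu d_{Q_S}-\mathbb E_\mu d_{\widehat Q_S}\le J_S-b_S+c\sqrt n.
$$
Choose $c_0$ to exceed this last constant by one. Since $J_S\le cn$ and $b_S\ge0$, the first two claims of (8) follow. The third follows from (14) for $Q_S$ and
$$
-\xi_S\le\Delta_S+|\chi_S|+(b_S-d_{Q_S})_+ .\qquad∎
$$

### C. Proof of Lemma 3

For an admissible box, define the potential
$$
F(\mathcal A)=\sum_S\log\big(\Delta_S(\mathcal A)/\sqrt n\big).
$$
By Lemma 2, $0\le F\le c\log n$.

*Cells.* Partition each $\mathcal A_u$ according to the integer parts of $X_u^\top\Sigma_S^{-1}X_u$ for all $S\ni u$. These numbers lie in $[0,cn]$, so $\mathcal A$ splits into $k\le n^c$ boxes, which we call cells. On a cell, each $\xi_S$ varies by at most $U$.

Put $\kappa=n^{-1/8}$. Call a cell $\mathcal B$ *good* if $\nu(\mathcal B)\ge1/(nk)$ and $\rho(\mathcal B)\ge(1-\kappa)\rho(\mathcal A)$. The second condition says $\mu(\mathcal B)\ge(1-\kappa)\nu(\mathcal B)$. By Lemma 1(ii), the other cells have total $\nu$-measure at most
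$$
1/n+c\eta(\log n)/\kappa=o(1).
$$
Their $\mu$-measure is then $o(1)$ as well.

By Lemma 1, each good cell contains a balanced box $\mathcal A'$ with
$$
\rho(\mathcal A')\ge(1-\kappa)\rho(\mathcal A),\qquad \log|\mathcal A'|\ge\log|\mathcal A|-cn^{1/4}.
$$
Choose one in each good cell, and call these boxes the children of $\mathcal A$.

*Descent.* Start from the balanced box that Lemma 1 gives inside the full message set. As long as some child satisfies $F(\mathcal A')\le F(\mathcal A)-1/\log n$, move to that child.

Over $O(\log^2n)$ steps, the total losses are $o(1)$ in $\rho$ and $o(\sqrt n)$ in $\log|\mathcal A|$. For large $n$, all boxes met in these steps, and their children, are therefore admissible. The range of $F$ forces the procedure to stop within $O(\log^2n)$ steps. Let $\mathcal A$ be the final box.

*Concentration.* Let $m$ lie in a good cell with child $\mathcal A'$, and let $\mu'$ be the weighted law on $\mathcal A'$. With $\xi_S$ defined from $\mathcal A$, concavity of the log-determinant gives
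$$
J_S(\mathcal A')\le J_S(\mathcal A)+\mathbb E_{\mu'}\xi_S\le J_S(\mathcal A)+\xi_S(m)+U.
$$
Put $\zeta_S=(\xi_S+U)/\Delta_S(\mathcal A)$. Then $0<\Delta_S(\mathcal A')/\Delta_S(\mathcal A)\le1+\zeta_S(m)$. Because the procedure stopped,
$$
\sum_S\log(1+\zeta_S)\ge-1/\log n\quad\text{on every good cell}.
$$

Let $\mathcal G$ be the union of the good cells, and let $\psi(x)=x-\log(1+x)\ge0$. Since $\mathbb E_\mu\zeta_S\le U/\sqrt n$,
$$
\mathbb E_\mu\Big[\mathbf 1_{\mathcal G}\sum_S\psi(\zeta_S)\Big]\le\frac1{\log n}+\sum_S\Big(\frac U{\sqrt n}+\mathbb E_\mu\big[\mathbf 1_{\mathcal G^c}(\zeta_S)_-\big]\Big).
$$
The last expectation is at most $c\,\mu(\mathcal G^c)^{1/2}=o(1)$, by Cauchy–Schwarz and (8). Hence $\zeta_S\to0$ in $\mu$-probability.

Finally, $\zeta_S$ varies by $o(1)$ on each cell, and $\mu$ and $\nu$ are $o(1)$-close on the partition by Lemma 1(ii). The convergence therefore holds under $\nu$ as well. ∎

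### D. Proof of Lemma 4

For $v\in S$, put $W_v=\Sigma_S^{-1/2}X_v$ and $\Gamma_v=\mathbb E_\pi W_vW_v^\top$. Then
$$
\sum_{v\in S}\Gamma_v+\Sigma_S^{-1}=I. \tag{15}
$$
Under $\mu$, consider $Y=\sum_{v\in S}W_v+\Sigma_S^{-1/2}z$. Since $S$ is tight, (8) and (F2) give a coupling
$$
Y=g+e,\qquad g\sim\mathcal N(0,I),\qquad \mathbb E\|e\|^2=O(\sqrt n). \tag{16}
$$

(a) By (16) and (F4), $Y^\top AY=\operatorname{tr}A+o_P(n)$. In the expansion of $Y^\top AY$, the cross terms are $O_P(\sqrt n)$ by (F6) and Lemma 1(i), and the noise term concentrates by (F4). So $\sum_{v\in S}W_v^\top AW_v/n$ differs from a deterministic sequence by a quantity tending to zero in $\mu$-probability.

Lemma 1(iii) now gives, for every real $t$,
$$
\prod_{v\in S}\big|\mathbb E_\pi e^{\mathrm itW_v^\top AW_v/n}\big|\to1.
$$
Thus each factor tends to one. The variables $W_v^\top AW_v/n$ are uniformly bounded, so taking $t$ small shows that their variances tend to zero.

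(b) First let $\theta$ be a deterministic sequence with
$$
\|\theta\|^2=O(n),\qquad \mathbb E(\theta^\top e)^2=o(n). \tag{17}
$$
Pass to a subsequence along which $\theta^\top\Gamma_v\theta/n\to s_v$ and $\theta^\top\Sigma_S^{-1}\theta/n\to s_0$. By tightness we may also assume $\theta^\top W_v/\sqrt n\Rightarrow\omega_v$. Fatou's lemma gives $\mathbb E\omega_v^2\le s_v$.

By (15)–(17), $\theta^\top Y/\sqrt n\Rightarrow\mathcal N(0,s_0+\sum_{v\in S}s_v)$ under $\mu$. Lemma 1(iii) factorizes the characteristic function of this variable in the limit. After cancelling the noise factor, we obtain
$$
\prod_{v\in S}\mathbb Ee^{\mathrm it\omega_v}=e^{-t^2\sum_{v\in S}s_v/2}.
$$
By (F3), each $\omega_v$ is normal. Their variances add up to $\sum_{v\in S}s_v$, while $\mathbb E\omega_v^2\le s_v$. This forces $\omega_v\sim\mathcal N(0,s_v)$, which proves the claim for every sequence satisfying (17).

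Consequently, for each constant $c'$, the claim holds uniformly over all $\theta$ with
$$
\|\theta\|^2\le c'n,\qquad \theta^\top\mathbb E[ee^\top]\theta\le n^{3/4}.
$$
For the random $\theta$ of the statement, these two quantities have means $O(n)$ and $O(\sqrt n)$. Apply Markov's inequality, let $n\to\infty$, and then let $c'\to\infty$. ∎

### E. Proof of Lemma 5

Suppose the claim fails along a sequence. We may take $K$ diagonal, with entries $\lambda_1\ge\dots\ge\lambda_n$. Let a double prime denote restriction to the last $n-r$ coordinates.

Condition on $g_i^2\le1/2$ for all $i\le r$, an event of probability at least $2^{-r}$. Under this conditioning,
$$
g^\top Kg-\operatorname{tr}K\le-r\lambda_r/2+\big(g''^\top K''g''-\operatorname{tr}K''\big),
$$
$$
g^\top B_jg-\operatorname{tr}B_j=g''^\top B_j''g''-\operatorname{tr}B_j''+O_P(r).
$$

Put $s=\max(\|K''\|_F,\sqrt r\lambda_r)$. Divide the centered form in $K''$ by $s$, reading it as zero if $s=0$, and divide those in $B_j''$ by $\sqrt n$. Since $\|K''\|_2\le s/\sqrt r$, (F4) shows that along a subsequence they converge jointly to a centered Gaussian vector $(\gamma_0,\dots,\gamma_k)$.

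The event $\mathcal E=\{|\gamma_j|<\delta/4\text{ for all }j\ge1\}$ has positive probability. Along a further subsequence, one of three cases holds throughout.

- If $s=0$, the power condition holds automatically.
- If $s=\|K''\|_F>0$, then $\gamma_0$ has variance 2, and $\mathbb P(\gamma_0<0,\mathcal E)=\mathbb P(\mathcal E)/2$ by symmetry.
- If $s=\sqrt r\lambda_r>0$, the allowance $r\lambda_r/(2s)$ tends to infinity.

In each case the conditional probability of (12) stays bounded away from zero. So (12) eventually has probability at least $4^{-r}$, a contradiction. ∎

## Appendix C. Proofs of Theorems 2 and 3

Here $\Lambda_u=K_u$, and $J_S\le n\mathsf C(P_S)$ by concavity. Since $V_{S,S}\le cn$, the probability in (4) can stay away from zero only if $J_S\ge b_S-O(\sqrt n)$ for all $S$. All the limits in Theorems 2 and 3 are continuous in the second-order rates, so we may let $\delta\downarrow0$ in (5) at the end.

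### A. The Range of the Dispersion

Suppose $J_S\ge n\mathsf C(P_S)-o(n)$. Put $a=1/(1+P_S)$ and $\Gamma_u=\Sigma_S^{-1/2}K_u\Sigma_S^{-1/2}$. The eigenvalues $\lambda_i$ of $a\Sigma_S$ satisfy
$$
\sum_i(\sqrt{\lambda_i}-1)^2\le\sum_i(\lambda_i-1-\log\lambda_i)\le2\big(n\mathsf C(P_S)-J_S\big)=o(n).
$$
By Cauchy–Schwarz, $\|a\Sigma_S-I\|_1=o(n)$. In particular, $\operatorname{tr}K_u=nP_u-o(n)$ for $u\in S$.

Because $K_u\preceq\Sigma_S$, we also have
$$
\|(\Sigma_S^{-1/2}-\sqrt aI)K_u^{1/2}\|_F^2\le\sum_i(1-\sqrt{\lambda_i})^2=o(n),
$$
and therefore
$$
\|\Gamma_u-aK_u\|_1=o(n). \tag{18}
$$

Formula (3) gives
$$
V_{S,S}=\tfrac12\operatorname{tr}(I-\Sigma_S^{-2})+\sum_{\substack{u<v\\u,v\in S}}\operatorname{tr}(\Gamma_u\Gamma_v). \tag{19}
$$
The first term is $n\mathsf V(P_S)+o(n)$. The second is nonnegative and equals
$$
\tfrac12\Big[\operatorname{tr}(I-\Sigma_S^{-1})^2-\sum_{u\in S}\operatorname{tr}\Gamma_u^2\Big].
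$$
By (18), $\operatorname{tr}\Gamma_u^2\ge(\operatorname{tr}\Gamma_u)^2/n=na^2P_u^2+o(n)$. For $S=[U]$ we conclude that
$$
\mathsf V(P)-o(1)\le V_{S,S}/n\le V^++o(1). \tag{20}
$$

### B. Proof of Theorem 3

The converse follows from (5), (20) and $J_{[U]}\le n\mathsf C(P)$.

For achievability, split $[0,n]$ into intervals $T_u$ of lengths $nP_u/P$. Let $D_u$ be diagonal, with $i$th entry the length of $[i-1,i]\cap T_u$. For $\kappa\in(0,1]$, take
$$
K_u=(1-\kappa)PD_u+\kappa P_uI.
$$
Then $\operatorname{tr}K_u=nP_u$ and $\sum_uK_u=PI$, so $J_{[U]}=n\mathsf C(P)$.

For a proper subset $S$, concavity gives
$$
J_S/n\ge(1-\kappa)\frac{P_S}{P}\mathsf C(P)+\kappa\,\mathsf C(P_S)>\frac{P_S}{P}\mathsf C(P).
$$
With rates proportional to the powers, only the sum constraint therefore matters in (4). By (19), its normalized variance is $V^+$ for $\kappa=1$ and $\mathsf V(P)+O(\kappa)+o(1)$ in general. Take $\kappa=1$ for $\varepsilon\ge1/2$, and let $\kappa\downarrow0$ for $\varepsilon\le1/2$. ∎

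### C. Proof of Theorem 2

Suppose first that $R_1+R_2=\mathsf C(P)$. Apply Appendix C-A with $S=\{1,2\}$, abbreviated to $12$, and assume $J_1\ge nR_1-o(n)$.

Along a subsequence, the spectral distribution of the bounded matrix $\Gamma_1/a$ converges to the law of a random variable $p$. Since $\Gamma_1\preceq I-\Sigma_{12}^{-1}$, we have $p\in[0,P]$. By (18), (F5) and $\Gamma_2=I-\Sigma_{12}^{-1}-\Gamma_1$,
$$
\mathbb Ep=P_1,\qquad \mathbb E\,\mathsf C(p)\ge R_1,\qquad \operatorname{tr}(\Gamma_1\Gamma_2)/n\to a^2\,\mathbb E[p(P-p)].
$$

Reweight the law of $p$ by the density $(P-p)/P_2$, and let $\bar p$ be the reweighted mean. Jensen's inequality gives
$$
h(\bar p)\le\frac{\mathbb E[(P-p)h(p)]}{P_2}=\frac{\mathsf C(P)-\mathbb E\,\mathsf C(p)}{P_2}\le\frac{R_2}{P_2}=h(p_0).
$$
Thus $\bar p\ge p_0$, and $\mathbb E[p(P-p)]=P_2\bar p\ge p_0P_2$. With (19) and (20),
$$
V^--o(1)\le V_{12,12}/n\le V^++o(1). \tag{21}
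$$

*Part (c).* The converse follows from (5) and (21). The choice $K_u=P_uI$ attains $V^+$, with both individual constraints slack.

To approach $V^-$, fix $p\in(p_0,P_1)$ and put $\vartheta=P_2/(P-p)$. Let $D$ be diagonal, with $i$th entry the length of $[i-1,i]\cap[0,\vartheta n]$, and take
$$
K_2=(P-p)D,\qquad K_1=PI-K_2.
$$
Then $J_{12}=n\mathsf C(P)$, while
$$
J_1/n\to\mathsf C(P)-P_2h(p)>R_1,\qquad J_2/n\to P_2\frac{\mathsf C(P-p)}{P-p}>P_2\frac{\mathsf C(P)}P\ge R_2.
$$
Only the sum constraint matters, and $V_{12,12}/n\to\mathsf V(P)+pP_2/(1+P)^2$. Let $p\downarrow p_0$.

*Part (b).* Here $p_0=P_1$, so (21) gives $V_{12,12}/n\to V^+$. Appendix C-A with $S=\{1\}$ gives $V_{1,1}/n\to\mathsf V(P_1)$. By (3),
$$
V_{1,12}=\tfrac12\operatorname{tr}\big((I-\Sigma_1^{-1})(I+\Sigma_{12}^{-1})\big).
$$
Both inverses are bounded and approach multiples of the identity in normalized Frobenius norm, so $V_{1,12}/n$ converges to (7).

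Every relevant sequence $K$ thus has the same limiting covariance. The choice $K_u=P_uI$ maximizes $J_1$ and $J_{12}$ simultaneously and leaves the constraint on user 2 slack. This proves (b).

*Part (a).* The same argument applies with the single constraint $S=\{1\}$. ∎
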